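\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title[Minimal log discrepancies and Sylvester's recursion]{Minimal log discrepancies of Calabi--Yau pairs and Sylvester's recursion}
\author{Claude}
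\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $1/M_n$ for the smallest minimal log discrepancy of a klt Calabi--Yau pair of dimension $n$ with standard coefficients. Esser, Totaro, and Wang conjectured that the numbers $M_n+1$ are the terms of Sylvester's sequence. We prove that for all large $n$, the number $M_n$ is an integer and obeys the predicted recursion $M_{n+1}=M_n(M_n+1)$. As applications, we show that the same sequence gives the smallest minimal log discrepancy of a klt Calabi--Yau variety up to a bounded factor, and the smallest volume of a pair of general type with standard coefficients on a logarithmic scale.
\end{abstract}

\maketitle

\section{Introduction}

A projective pair $(X,\Delta)$ is called \textit{Calabi--Yau} when $K_X+\Delta\sim_{\Q}0$. The quotient of a Calabi--Yau variety by a finite group is such a pair, and its coefficients are \textit{standard}, that is, of the form $1-\frac1m$. By work of Hacon, M\textsuperscript{c}Kernan, and Xu \cite{HMX}, the minimal log discrepancy (mld) of a klt Calabi--Yau pair with standard coefficients is bounded away from zero in each dimension. Their argument gives no value for the bound.

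The expected value comes from Sylvester's sequence $s_0=2$, $s_{j+1}=s_j(s_j-1)+1$. Jihao Liu found a pair on $\mathbb{P}^n$ with mld $1/(s_{n+1}-1)$, and Esser, Totaro, and Wang conjectured that it is optimal \cite[Conjecture 3.2]{ETW}. Esser \cite{Esser} used mirror symmetry to compute the mld of toric quotients of Delsarte hypersurfaces. This led to klt Calabi--Yau \textit{varieties} whose mld is within a bounded factor of Liu's value \cite{Esser,ET}. Koll\'ar proposed a closely related pair of general type, of volume $(s_{n+2}-1)^{-n}$, as the one of smallest volume \cite{Kollarlog}.

Sharp lower bounds have been harder to find than examples. The conjecture on the mld is proved in dimensions at most $2$ in \cite{ETW}, and further optimal results for surfaces appear in \cite{LS,HS}. Our main theorem shows that the true extremal values follow Sylvester's recursion in every large dimension. We assume nothing about the pairs beyond the klt condition and standard coefficients.

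\begin{theorem}[Theorem \ref{main}]\label{intromain}
There are an integer $n_0$ and integers $M_n$, for $n\geq n_0$, satisfying
$$M_{n+1}=M_n(M_n+1),$$
such that the smallest mld of a klt Calabi--Yau pair of dimension $n$ with standard coefficients is exactly $1/M_n$.
\end{theorem}

In particular $M_n\sim\exp(\gamma2^n)$ for a constant $\gamma$. The same sequence governs the other two problems above.

\begin{theorem}[Theorems \ref{varieties} and \ref{volume}]\label{introapps}\hfill
\begin{enumerate}
\item There is a constant $C$ such that, for all large $n$, the smallest mld of a klt Calabi--Yau variety of dimension $n$ lies between $1/M_n$ and $C/M_n$.
\item The smallest volume of a log canonical pair of general type of dimension $n$ with standard coefficients is $M_{n+1}^{-n(1+o(1))}$.
\end{enumerate}
\end{theorem}

We do not determine $\gamma$, and our $n_0$ is not effective, so the conjecture of \cite{ETW} is not completely settled here. What remains of it is the single equality $\gamma=\gamma_0$, where $\gamma_0=\lim2^{-n}\log s_{n+1}=0.937\ldots$. That equality holds if and only if Esser's varieties are optimal up to a bounded factor (Corollary \ref{equivalent}).

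The proof descends from a nearly extremal pair to one of dimension one less. For this we need a non-klt divisor of very low degree. We find it by applying the successive minima of Ambro and Ito \cite{AI} to the \textit{cone} over the pair. The cone carries a volume form, and so does each subvariety through a very general point. This gives inequalities among the minima, similar to Averkov's product-sum inequalities for lattice simplices \cite{Averkov}. They lose a factor $\exp(O(n^3))$, which is negligible on a doubly exponential scale. The descent step has no loss at all, and a numerical argument then forces the recursion. The result is a geometric counterpart of the theorem of Kova\v{c} and Tang that the best Egyptian underapproximations of a rational number are eventually greedy \cite{KT}.

Section \ref{background} reduces the problem to certain Fano varieties of Picard number $1$ and recalls the facts we need on volumes and successive minima. Section \ref{cones} proves the estimates on cones, including the theorem on volumes. Section \ref{mainsection} contains the descent and the proof of Theorem \ref{intromain}. Section \ref{applications} treats Calabi--Yau varieties.

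\section{Notation and Background}\label{background}

We work over $\C$ and follow \cite{Kollarsing} for singularities of pairs. Boundaries have rational coefficients, and we count $1$ as a standard coefficient. For $\Q$-divisors, $D\sim D'$ means that $D-D'$ is principal. A projective lc pair with $K_X+\Delta\equiv0$ is Calabi--Yau \cite{Gongyo}. All implied constants are absolute, and $o(1)$ refers to $n\to\infty$, uniformly in the varieties considered.

We'll freely use inversion of adjunction \cite[Theorem 4.9]{Kollarsing} and three results of \cite{BCHM}. A klt pair of general type has a canonical model. A projective $\Q$-factorial dlt pair whose log canonical class is not pseudoeffective has an MMP ending in a Mori fiber space. An exceptional divisor of log discrepancy less than $1$ over a klt pair can be extracted by itself, on a $\Q$-factorial model.

\subsection{Calabi--Yau pairs with a coefficient close to one}

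The reductions in this subsection follow the method of \cite{MP} and \cite{HMX}.

\begin{definition}
Let $0<t<\frac12$. Call a coefficient \textit{$t$-large} if it lies in $[1-t,1)$. A \textit{$t$-pair} is an lc Calabi--Yau pair in which each coefficient is standard or $t$-large, and at least one is $t$-large. For $n\geq1$, let $\delta_n$ be the infimum of those $t$ for which a $t$-pair of dimension $n$ exists, and set $M_n=1/\delta_n$.
\end{definition}

We have $\delta_n>0$ by the global ACC \cite[Theorem 1.5]{HMX}. Also $\delta_1=\frac16$, and products with elliptic curves show that $\delta_{n+1}\leq\delta_n$. By extracting a divisor that computes the mld, we see that
\begin{equation}\label{mldbound}
\operatorname{mld}(X,\Delta)\geq1/M_n
\end{equation}
for every klt Calabi--Yau pair of dimension $n$ with standard coefficients.

These coefficients behave well under adjunction \cite[Section 3.3]{Kollarsing}. Let $(X,E+\Delta)$ be lc, with $E$ prime and with each coefficient of $\Delta$ standard or $t$-large. For a prime divisor $Q$ on the normalization $E^\nu$, there are two possibilities.
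\begin{itemize}
\item The coefficient of $Q$ in the different is $1$, and $Q$ lies on no $t$-large component.
\item Along $Q$, the variety $X$ has a cyclic quotient singularity of some order $r\geq 1$, and at most one component $C$ of $\Delta$ contains $Q$. Weil divisors restrict with coefficient in $\frac1r\Z$ along $Q$, and $C$ restricts with coefficient $\frac1r$. The different has coefficient $1-\frac ar$, where $1-a$ is the coefficient of $C$ (and $a=1$ if there is no $C$).
\end{itemize}

\begin{lemma}\label{raise}
Let $(X,\Delta)$ be an lc pair of dimension $n\geq2$ whose coefficients are standard or $t$-large, with $t<\delta_{n-1}$. Let $D\geq0$ be $\Q$-Cartier and supported on the $t$-large components. If $\Delta+D$ has coefficients at most $1$, then $(X,\Delta+D)$ is lc.
\end{lemma}

\begin{proof}
Otherwise, for some $0\leq c<1$, the pair $(X,\Delta+cD)$ is lc and has an lc center inside a component with a $t$-large coefficient $a$. By \cite[Lemma 5.1]{HMX}, there is then an lc Calabi--Yau pair of dimension less than $n$ whose coefficients arise from those of $\Delta+cD$ by adjunction. One of them has the form $(r-1+f+ia)/r$, with $i\geq1$ and with $f$ standard or $t$-large. Since $a>\frac12$, we must have $i=1$ and $f=0$. So this is a $t$-pair, a contradiction.
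\end{proof}

Suppose that $B$ has standard coefficients less than $1$. For each prime divisor $Q$, write its coefficient in $B$ as $1-1/m_Q$. A $\Q$-divisor is \textit{$B$-integral} if it is an integer combination of the divisors $Q/m_Q$. Let $\Cl(X,B)$ be the group of $B$-integral divisors modulo principal divisors.

\begin{definition}
A \textit{basic triple} $(X,B,S)$ consists of a $\Q$-factorial projective variety $X$ of Picard number $1$, a klt pair $(X,B)$ with standard coefficients, and a prime divisor $S$, such that $(X,B+S)$ is lc and $K_X+B+S\equiv\delta S$ with $0<\delta<\frac12$.

Here $X$ is Fano, so $\Cl(X,B)$ is finitely generated of rank $1$. Normalize the degree of $\Q$-divisors so that $\deg D=|\Cl(X,B)/\Z D|$ for ample $B$-integral $D$. The \textit{type} of the triple is the pair of positive integers
$$(k,d)=(\deg(K_X+B+S),\ \deg S),$$
and its \textit{ratio} is $\rho=d/k=1/\delta$.
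\end{definition}

The pair $(X,B+(1-\delta)S)$ is then a klt $\delta$-pair, so $\rho\leq M_n$ in dimension $n$.

\begin{lemma}\label{reduce}
Let $(X,\Delta)$ be a $t$-pair of dimension $n\geq2$ with $t<\delta_{n-1}/2$, and let $S$ be a component with $t$-large coefficient $1-\delta$. Then $(X,\Delta)$ is klt. Moreover, there is a birational contraction $X\dashrightarrow X'$ taking $\Delta$ to $B+(1-\delta)S$, where $(X',B,S)$ is a basic triple and $B$ has coefficients less than $1-t$.
\end{lemma}

\begin{proof}
Pass to a $\Q$-factorial dlt modification and run a $(K+\Delta-\eta S)$-MMP for a small $\eta>0$. It is crepant for $K+\Delta$, does not contract $S$, and ends with a Mori fiber space $X'$ on which $S$ is relatively ample. The general fiber is a $t$-pair, so the base is a point.

Suppose that a second component on $X'$ has coefficient at least $1-t$. Label the two components $S_1,S_2$ so that $S_1$ is $t$-large, and either $S_2$ has coefficient $1$ or $S_1-S_2$ is nef. By Lemma \ref{raise}, we may raise the coefficient of $S_2$ to $1$. Lowering the coefficient of $S_1$ by at most $t$ restores the Calabi--Yau condition. Adjunction to $S_2^\nu$ now gives a $2t$-pair of dimension $n-1$, which is impossible.

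So $B$ has coefficients less than $1-t$. Since $(X',B)$ is dlt, it is klt, and $(X',B+S)$ is lc by Lemma \ref{raise}. Hence $(X',B+(1-\delta)S)$ is klt. So is $(X,\Delta)$, and the dlt modification was small.
\end{proof}

\begin{lemma}\label{greedy}
If a basic triple of dimension $n$ has ratio $\rho$, then $M_{n+1}\geq\rho(\rho+1)$, with strict inequality unless $\rho$ is an integer. For every $n\geq1$, the number $M_n$ is the supremum of the ratios in dimension $n$, and $M_{n+1}\geq M_n(M_n+1)$.
\end{lemma}

\begin{proof}
Let $R=\bigoplus_mH^0(X,mS)$, let $f\in R_1$ define $S$, and let $C=\Proj R[z]$, where $z$ has degree $1$. Write $B_C$ for the cone over $B$. The pair
$$\bigl(C,\ B_C+\{z=0\}+(1-\delta)\{f=cz\}\bigr)$$
is Calabi--Yau. It is lc for $c=0$, as a cone over an lc Calabi--Yau pair. So it is lc for general $c$, and by rescaling for $c=1$. The involution $z\mapsto f-z$ exchanges the last two divisors. Taking a convex combination, we get an lc Calabi--Yau pair in which they have coefficients $1-\frac1m$ and $1-(\delta-\frac1m)$, for $m=\lfloor\rho\rfloor+1$. Thus $\delta_{n+1}\leq\frac1\rho-\frac1m$, which proves the first claim.

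The rest follows by induction, starting from the triple on $\mathbb{P}^1$ of ratio $6$. Indeed, once $M_{n+1}\geq M_n(M_n+1)>2M_n$, Lemma \ref{reduce} shows that $M_{n+1}$ is the supremum of the ratios in dimension $n+1$.
\end{proof}

It follows that $2^{-n}\log M_n$ increases to a limit $\gamma\in(0,\infty]$.

\subsection{Restricted Volumes}

Let $v_n$ be the infimum of $\vol(K_X+B)$ over projective lc pairs of dimension $n$ with standard coefficients and $K_X+B$ big, and let $v_0=1$. It is positive and attained \cite[Theorem 1.3]{HMX}. By perturbing on a log resolution and passing to the canonical model, we get the same infimum from klt pairs with $K_X+B$ ample.

Let $L$ be a big $\Q$-divisor on a smooth projective variety $Z$ of dimension $j$. By \cite{BFJ}, there is a curve class $\langle L^{j-1}\rangle$ which is nonnegative on pseudoeffective divisors, has degree $\vol(L)$ on $L$, and has degree $\vol_{Z|E}(L)$ on each prime divisor $E$. This restricted volume is positive exactly when $E$ is not in the augmented base locus $\mathbf{B}_+(L)$. In particular,
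\begin{equation}\label{restricted}
\vol(L)\geq t\vol_{Z|E}(L)\quad\text{whenever $L-tE$ is pseudoeffective.}
\end{equation}

\begin{lemma}\label{boundary}
Let $(Z,\Psi)$ be a projective log smooth pair of dimension $j\geq1$ with standard coefficients and with $L=K_Z+\Psi$ big. Let $D$ be a big effective $\Q$-divisor supported on $\lfloor\Psi\rfloor$. Then some component $E$ of $D$ has $\vol_{Z|E}(L)\geq v_{j-1}$. Moreover, $\vol(L)\geq v_{j-1}/M_j$.
\end{lemma}

\begin{proof}
Since $\langle L^{j-1}\rangle\cdot D>0$, some component $E$ of $D$ is not in $\mathbf{B}_+(L)$. This remains true if we replace the other coefficients equal to $1$ by $1-\frac1m$ for large $m$. Call the new log canonical divisor $L'$. The new pair is plt, and $L'$ is $\Q$-linearly equivalent to an ample divisor plus an effective divisor not containing $E$. So $(1+\eta)L'$ is the log canonical class of a klt pair for small $\eta>0$, and $L'$ has an ample model. The divisor $E$ survives on that model, and adjunction makes it a pair of general type with standard coefficients and volume $\vol_{Z|E}(L')\leq\vol_{Z|E}(L)$. This proves the first claim.

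Suppose that $L-tE$ is not pseudoeffective for some rational $t<\delta_j$, and run its MMP. On a general fiber $F$ of the resulting Mori fiber space, $L\equiv t'E$ with $0<t'<t$. The pair $(F,\Psi-t'E)$ is lc, by Lemma \ref{raise} if $\dim F\geq2$, and so it is a $t$-pair. This contradiction and \eqref{restricted} give the second claim.
\end{proof}

\subsection{Successive Minima}

Let $\xi$ be an ample $\Q$-Cartier divisor on a projective variety of dimension $N$, and let $p$ be a very general point. Write $\Bs(t)$ for the intersection of all effective $\Gamma\sim_{\Q}\xi$ with $\mult_p\Gamma>t$. The \textit{successive minimum} $\epsilon_i$ is the least $t$ for which $\Bs(t)$ has codimension less than $i$ at $p$. Thus $\epsilon_1\geq\cdots\geq\epsilon_N$. Ambro and Ito \cite{AI} show that $\epsilon_N$ is the Seshadri constant at $p$, and that
\begin{equation}\label{minkowski}
\xi^N\leq N!\,\epsilon_1\cdots\epsilon_N.
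\end{equation}
We also need the differentiation lemma of Ein, K\"uchle, and Lazarsfeld (\cite[Proposition 2.3]{EKL}; see \cite[Section 3]{AI}). It says that if $Z$ is a component of $\Bs(t)$ through $p$, then $\mult_Z\Gamma\geq\mult_p\Gamma-t$ for every effective $\Gamma\sim_{\Q}\xi$.

It will be convenient to set $a_j=1/\epsilon_{N-j}$, so that $a_0\geq\cdots\geq a_{N-1}$.

\begin{lemma}\label{center}
Suppose that $a_{j-1}>2a_j$. Then there are a subvariety $Z$ of dimension $j$ through $p$ and an effective $\Delta\sim_{\Q}\lambda\xi$, with $\lambda\leq3Na_j$, such that $\Delta$ is lc at the generic point of $Z$, has $Z$ as an lc center, and
$$\xi^j\cdot Z\leq\frac{3^NN!}{a_0\cdots a_{j-1}}.$$
\end{lemma}

\begin{proof}
Let $c=N-j$, so that $\epsilon_c>2\epsilon_{c+1}$. Let $Z$ be a component of $\Bs(\epsilon_{c+1})$ through $p$ of codimension $c$. For $i\leq c$, let $\mathfrak{d}_i\subset|m\xi|$ consist of the members with multiplicity greater than $\frac56m\epsilon_i$ at $p$. For suitable $m$, the base locus of $\mathfrak{d}_i$ has codimension at least $i$ at $p$. Each member of $\mathfrak{d}_i$ has multiplicity at least $m\epsilon_i/3$ along $Z$.

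General members of $\mathfrak{d}_1,\ldots,\mathfrak{d}_c$ meet properly at $p$, so B\'ezout's theorem gives $(\xi^j\cdot Z)\prod_{i\leq c}(\epsilon_i/3)\leq\xi^N$. With \eqref{minkowski}, this bounds the degree. Since $Z$ is a component of the base locus of $\mathfrak{d}_c$, the lc threshold of $\mathfrak{d}_c$ at its generic point is computed by a divisor centered at $Z$. That threshold is at most $3c/(m\epsilon_c)$. Take $\Delta$ to be the threshold times an average of many general members.
\end{proof}

\section{Successive Minima of Cones}\label{cones}

\subsection{The cone and its volume form}\label{setup}

Let $(X,B)$ be a projective klt pair of dimension $n\geq2$ with standard coefficients, and let $A$ be an ample $B$-integral divisor. Let $S$ be a reduced divisor such that $(X,B+S)$ is lc and
$$K_X+B+S\sim kA$$
for a positive integer $k$. We assume that either $S=0$, or $S\sim dA$ for an integer $d>k$. Set $N=n+1$ and
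$$R=\bigoplus_{m\geq0}H^0(X,\lfloor mA\rfloor)T^m,\qquad Y=\Spec R,\qquad\overline{Y}=\Proj R[z].$$
When $S\neq0$, let $f\in R_d$ define it. We also allow a finite abelian group $G$ to act faithfully on $X$, preserving $B$, $S$, and $A$. It then acts on $R$.

Blowing up the vertex of $\overline{Y}$ gives a Seifert $\mathbb{P}^1$-bundle $\pi\colon P\to X$, with disjoint sections $X_0$ and $X_\infty$ \cite[Section 9.3]{Kollarsing}. The class $\xi=X_\infty$ is ample on $\overline{Y}$, with $\xi^N=A^n$, and $\pi^*A\sim X_\infty-X_0$. The relation above forces $A$ to have denominator exactly $m_Q$ along each prime divisor $Q$. Hence, with $\partial=X_0+X_\infty+\pi^*S$, we have
$$K_P+\partial=\pi^*(K_X+B+S),\qquad(K_P+X_\infty)|_{X_\infty}=K_X+B.$$
The pair $(P,\partial)$ is lc, and it is klt away from $\partial$.

Choose a rational $n$-form $\eta$ on $X$ with $\dv\eta+B+S=kA$. The form $\omega=T^{-k}\eta\wedge dT/T$ has weight $-k$, and
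$$\dv\omega+\partial=k(X_\infty-X_0).$$
In particular, $K_P$ is Cartier away from $\partial$, so $P$ is canonical there.

\begin{lemma}\label{leaves}
Let $\Delta\sim_{\Q}\lambda\xi$ be effective. Let $Z$ be either $P$ or an lc center of $(P,\partial+\Delta)$, of dimension $j\geq1$ and passing through a very general point. Set $\mu=k+\lambda$ and $V=\xi^j\cdot Z$.
\begin{enumerate}
\item We have $\mu^jV\geq v_{j-1}$. If $Z$ is $\Gm$-invariant, then $\mu^{j-1}V\geq v_{j-1}$.
\item If $S\neq0$, $\mu<d$, and $j\geq2$, then $d\mu^{j-1}V\geq v_{j-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde{Z}\to Z^\nu$ be a sufficiently high log resolution, let $\Psi$ be the reduced preimage of $\partial$, and let $L=K_{\widetilde{Z}}+\Psi$. We first bound $L$ from both sides.

Since $Z$ passes through a very general point, it is a general member of a covering family. We may assume that the total space is log smooth over the base and generically finite over $P$. Pull back $\omega$, divide by a local volume form on the base, and restrict to the fiber. As $(P,\partial)$ is lc and $P\setminus\partial$ is canonical, the ramification formula gives a nonzero rational $j$-form $\omega_Z$ with
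\begin{equation}\label{lower}
\dv\omega_Z+\Psi\geq k(X_\infty-X_0)|_{\widetilde{Z}}.
\end{equation}

Next, we use adjunction for lc centers \cite[Theorem 1.2]{FH}, which does not require the pair to be lc away from the generic point of $Z$. It writes the pullback of $K_P+\partial+\Delta\equiv\mu\xi-kX_0$ as the sum of $K_{\widetilde{Z}}$, a nef divisor, and a divisor whose image on $Z^\nu$ is effective. That image has coefficient at least $1$ along each divisor lying over the non-lc locus or over an lc center not containing $Z$. (To get this on every branch of $Z$, apply part (v) of the theorem \'etale locally.) This covers all divisors over $\partial$. Therefore, for some effective $\Xi$ exceptional over $Z^\nu$,
\begin{equation}\label{upper}
(\mu\xi-kX_0)|_{\widetilde{Z}}-L+\Xi\quad\text{is pseudoeffective.}
\end{equation}

\textbf{Case 1}: Suppose that $Z$ is not invariant. Then $\pi^*A$ is big on $Z$, so $L$ is big by \eqref{lower}. The divisor $X_\infty$ is also big on $Z$. Lemma \ref{boundary} gives a divisor $E$ over $X_\infty$ with $\vol_{\widetilde{Z}|E}(L)\geq v_{j-1}$. The class $L^+=L+kX_0$ is represented by the effective divisor $\dv\omega_Z+\Psi+kX_0$. Its coefficient along $E$ is positive by \eqref{lower}, and it is an integer because $X_0$ misses $X_\infty$. So \eqref{upper} and \eqref{restricted} give
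$$\mu^jV\geq\vol(L^+)\geq\vol_{\widetilde{Z}|E}(L^+)\geq v_{j-1}.$$

\textbf{Case 2}: Suppose that $Z=\pi^{-1}(Z_0)$. Then $V=A^{j-1}\cdot Z_0$, and we may assume $j\geq2$. Take a log resolution $W\to Z_0$ of the restrictions of $A$ and $S$. Define $\Theta$ to have coefficient $1$ on the preimage of $S$, and coefficient $1-\frac1q$ on any other prime divisor where $A|_W$ has denominator $q$. On the normalization of $P\times_XW$, the canonical class plus the reduced preimage of $\partial$ is the pullback of $K_W+\Theta$. By \eqref{lower}, $K_W+\Theta$ is big. On this Seifert bundle, a class $\pi^*D+\lambda\xi$ is pseudoeffective only if $D+\lambda A$ is. So \eqref{upper} shows that $\mu A-K_W-\Theta$ is pseudoeffective up to divisors exceptional over $Z_0^\nu$. Hence $v_{j-1}\leq\vol(K_W+\Theta)\leq\mu^{j-1}V$. As $\mu\geq1$, this proves (1).

For (2), let $F_c\sim d\xi$ be the closure of $\{f=c\}$, for $c\neq0$. It meets $\partial$ only inside $X_\infty$, and $K_P+X_0+X_\infty\equiv(k-d)\xi$ on $F_c$. If $Z$ were contained in some $F_c$, adjunction for $(P,X_0+X_\infty+\Delta)$ would give \eqref{upper} with $\mu-d<0$ in place of $\mu$. That contradicts \eqref{lower}.

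So $f$ is not constant on $Z$. For very general $c$, let $Z'$ be a component of $Z\cap F_c$ through a very general point. It is not invariant, and it is an lc center of $(P,X_0+X_\infty+\Delta+F_c)$. Adjunction for this pair gives \eqref{upper} on $Z'$ with the same $\mu$. Case 1 now shows that $v_{j-2}\leq\mu^{j-1}(\xi^{j-1}\cdot Z')\leq d\mu^{j-1}V$.
\end{proof}

Let $a_0\geq\cdots\geq a_n$ be the inverse minima of $(\overline{Y},\xi)$. Put
$$b_j=\max\{a_j,k\}\quad(0\leq j\leq n),\qquad b_N=k.$$
The next lemma passes from the Seshadri constant of the cone back to the volume of $X$. The condition $k>0$ is essential here, as weighted projective spaces show.

\begin{lemma}\label{jacobian}
The ring $R$ contains algebraically independent homogeneous elements $h_0,\ldots,h_n$ of degree at most $(N+2)b_0$. If $S\neq0$, they may be taken divisible by $f$, so $d\leq(N+2)b_0$. Moreover,
$$A^n\geq|G|\,\bigl(2(N+1)^3b_0\bigr)^{-n}.$$
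\end{lemma}

\begin{proof}
Let $m=\lfloor(N+1)a_0\rfloor+1$. On a resolution of $P$, the divisor $K+\lceil m\xi\rceil$ separates $1$-jets at a very general point, by Kawamata--Viehweg vanishing. Its sections have the form $h\omega$, where $h\in R$ has degree at most $m+k-1$ and vanishes on $\pi^*S$. Taking homogeneous components and $G$-eigenvectors gives the $h_i$.

Write $dh_0\wedge\cdots\wedge dh_n=J\omega$. Then $J\in R$ is a $G$-eigenvector of degree $e=k+\sum\deg h_i\leq(N+1)^2b_0$. Let $\theta_0,\ldots,\theta_n$ be the commuting derivations of $\C(Y)$ dual to the forms $d\log h_i$. By Cramer's rule, $J\theta_i$ maps $R_s$ to $R_{s+e}$. Hence
\begin{equation}\label{derivatives}
\theta_{i_1}\cdots\theta_{i_r}\log J\in J^{-2r}R_{2re}\qquad(r\geq1),
\end{equation}
and these functions lie in $\C(X)^G$. We claim that those with $r\leq n$ generate a field of transcendence degree $n$. Granting this, a subsystem of $|2neA|$ defines a generically finite map of degree at least $|G|$, and the lemma follows.

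Let $\Omega_r$ be the $\C(Y)$-span of the differentials of the functions \eqref{derivatives} of order at most $r$, with $\Omega_0=0$. If the claim fails, then $\Omega_r=\Omega_{r+1}$ has dimension less than $n$ for some $r<n$. This subspace is stable under every $\theta_i$, acting on coefficients in the basis $d\log h_j$. So its reduced echelon basis has constant coefficients. Therefore $\Omega_{r+1}$ is annihilated by a constant combination $\theta$ of the $\theta_i$ which is not a multiple of the Euler field. We get $\theta_i\theta\log J=0$ for all $i$, so $\theta\log J$ is constant.

Let $\mathbb{T}$ be the $n$-dimensional torus whose characters are the Laurent monomials of degree zero in the $h_i$. Then $\C(X)$ is finite over $\C(\mathbb{T})$, and $\theta$ induces a nonzero invariant vector field on $\mathbb{T}$. Write $h_0=gT^s$ and $\Gamma=\dv g+sA\geq S$. The $s$-canonical form $\sigma=g^k\eta^s$ satisfies
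$$-\tfrac1s\dv\sigma=B+S-\tfrac ks\Gamma.$$
All log discrepancies of this sub-pair are positive. On the other hand, $\sigma$ is the $s$th power of an invariant volume form on $\mathbb{T}$, multiplied by
$$\varphi=h_0^k(h_0\cdots h_n/J)^s\in\C(X).$$
So $\varphi$ has positive order along every divisor lying over a toric divisor of a compactification of $\mathbb{T}$. Its norm $\overline{\varphi}\in\C(\mathbb{T})$ thus has positive order along every toric divisor.

But $\theta\log\overline{\varphi}$ is constant. If we write $\overline{\varphi}$ as a quotient of coprime Laurent polynomials, each of them divides its own $\theta$-derivative, and so is an eigenvector of $\theta$. Hence some nonzero cocharacter of $\mathbb{T}$ is constant on both Newton polytopes. The orders of $\overline{\varphi}$ along that cocharacter and its negative add up to zero, a contradiction.
\end{proof}

We say that there is a \textit{gap} at $j$, for $1\leq j\leq N$, if $b_{j-1}>2b_j$. At a gap, we obtain $Z$ and $\Delta$ as in Lemma \ref{leaves}, with
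\begin{equation}\label{gap}
\dim Z=j,\qquad\mu\leq4Nb_j,\qquad V\leq\frac{3^NN!}{b_0\cdots b_{j-1}}.
\end{equation}
For $j\leq n$ this is Lemma \ref{center}. For $j=N$, take $Z=P$ and $\Delta=0$, and use \eqref{minkowski}. We may always remove $X_\infty$ from $\Delta$, since this only lowers $\lambda$.

\begin{lemma}\label{nonklt}
There is an effective $\Gamma\sim_{\Q}\lambda A$, with $\lambda\leq4N2^nb_n$, such that $(X,B+\Gamma)$ is not klt.
\end{lemma}

\begin{proof}
If there is no gap at any $j\leq n$, then $b_0\leq2^nb_n$. Take the divisor of $h_0$, which is nonzero, effective, and $B$-integral. Otherwise let $j\leq n$ be the last such gap, so that $b_j\leq2^nb_n$. The center $Z$ has positive dimension and therefore meets $X_\infty$. By inversion of adjunction, $\Gamma=\Delta|_{X_\infty}$ works.
\end{proof}

\subsection{Inequalities among the minima}

Set
$$\kappa_j=\log(b_0/b_j),\qquad\Sigma_j=\kappa_0+\cdots+\kappa_{j-1}.$$
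Comparing Lemma \ref{jacobian} with \eqref{minkowski}, we find that
\begin{equation}\label{product}
b_n=k\qquad\text{or}\qquad\log(|G|\,b_n)\leq\Sigma_n+O(n^2).
\end{equation}
Let $\ell_j=\max_{i\leq j}\log(1/v_i)$, and define numbers $\Phi_j$ by
\begin{equation}\label{Phi}
\Phi_1=0,\qquad\Phi_{j+1}-\Phi_j=\frac{\Phi_j+\ell_{j-1}}{j}.
\end{equation}

\begin{proposition}\label{estimates}
For $1\leq j\leq N$,
$$\Sigma_j\leq\Phi_j+O(n^3),\qquad\kappa_j\leq\Phi_{j+1}-\Phi_j+O(n^3).$$
If $S\neq0$ and $d>4Nk$, then moreover
$$\kappa_N\leq\Phi_{n+1}-\Phi_n+O(n^3),\qquad\Sigma_n\leq\Phi_{n-1}+\kappa_N-\log(d/k)+O(n^3).$$
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{basic}
j\kappa_j-\Sigma_j\leq\ell_{j-1}+O(n^2).
\end{equation}
At a gap, this follows from \eqref{gap} and Lemma \ref{leaves}(1). If there is no gap at $j$, the left side exceeds its value at $j-1$ by $j(\kappa_j-\kappa_{j-1})\leq j\log2$. These errors add up to $O(n^2)$, so the claim holds. It can be rewritten as
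$$\frac{\Sigma_{j+1}}{j+1}-\frac{\Sigma_j}{j}\leq\frac{\ell_{j-1}+O(n^2)}{j(j+1)}=\frac{\Phi_{j+1}}{j+1}-\frac{\Phi_j}{j}+\frac{O(n^2)}{j(j+1)}.$$
Summing gives the bound on $\Sigma_j$. The bound on $\kappa_j$ then follows from \eqref{basic} and \eqref{Phi}.

Now assume that $S\neq0$ and $d>4Nk$. Let $i$ be the last index with $4Nb_i\geq d$. It exists by Lemma \ref{jacobian}, and $i\leq n$. We have
\begin{equation}\label{deleted}
\kappa_i\leq\log(b_0/d)+\log4N.
\end{equation}
Delete $\kappa_i$ from the list $\kappa_0,\ldots,\kappa_N$, and call the new list $\kappa'_0,\ldots,\kappa'_n$, with partial sums $\Sigma'_j$. We check that it still satisfies \eqref{basic} for $1\leq j\leq n$.

For $j<i$ nothing has changed. For $j\geq i$, we have $\kappa'_j=\kappa_{j+1}$ and $\Sigma'_j=\Sigma_{j+1}-\kappa_i$. If there is a gap at $j+1$, then $\mu<d$ in \eqref{gap}, and Lemma \ref{leaves}(2) gives
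$$j\kappa_{j+1}-\Sigma_{j+1}+\log(b_0/d)\leq\ell_{j-1}+O(n^2).$$
With \eqref{deleted}, this is the required inequality. If there is no gap at $j+1$, we lose at most $j\log2$. The comparison is with the old inequality at $j$ when $j=i$, and with the new inequality at $j-1$ when $j>i$.

Since $\kappa'_0\leq\kappa_1=O(n^2)$, the first part of the proof applies to the new list. To finish, note that $\kappa_N=\kappa'_n$, that $\Sigma_n\leq\Sigma'_{n-1}+\kappa_i$, and that $\log(b_0/d)=\kappa_N-\log(d/k)$.
\end{proof}

A basic triple $(X,B,S)$ of type $(k,d)$ fits into this setting after a finite cover. Let $\tau$ be the order of the torsion subgroup of $\Cl(X,B)$, and choose a $B$-integral divisor $A$ of degree $\tau$. The \textit{torsion cover} is the abelian cover $\widetilde{X}\to X$ of degree $\tau$ on which all torsion classes become principal. Let $G$ be its group. The pair $(X,B)$ pulls back to a klt pair $(\widetilde{X},\widetilde{B})$ with standard coefficients, and the cover is unramified at the generic point of $S$. The hypotheses of Section \ref{setup} hold on $\widetilde{X}$, with $k/\tau$ and $d/\tau$ in place of $k$ and $d$.

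\subsection{Volumes and non-klt divisors}

We can now identify the growth of $\Phi_n$ with that of $M_n$.

\begin{theorem}\label{volume}
The limit $\gamma=\lim2^{-n}\log M_n$ is finite. We have $\Phi_n\sim\log M_n$ and $\log(1/v_n)\sim n\log M_{n+1}$.
\end{theorem}

\begin{proof}
Take a klt pair with standard coefficients and $A=K_X+B$ ample, so that $S=0$ and $k=1$. Lemma \ref{jacobian} and \eqref{product} give
\begin{equation}\label{crude}
\log(1/A^n)\leq n(\log b_n+\kappa_n)+O(n^2),\qquad\log b_n\leq\Phi_n+O(n^3).
\end{equation}
By Proposition \ref{estimates}, it follows that $\ell_n\leq n\Phi_{n+1}+O(n^4)$. Normalize by setting $\phi_n=\Phi_n/2^n$ and $c_n=\ell_n/(n2^{n+1})$. Writing $\varepsilon_n$ for any error of size $O(n^32^{-n})$, we have
\begin{equation}\label{average}
\phi_{n+1}=\frac{n+1}{2n}\phi_n+\frac{n-1}{2n}c_{n-1},\qquad c_n\leq\phi_{n+1}+\varepsilon_n.
\end{equation}
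So both sequences are bounded.

Next, take a basic triple of ratio $\rho\geq M_n/2>4N$. On its torsion cover, Lemma \ref{jacobian} gives $\log\rho\leq\kappa_N+\log(N+2)$. By Proposition \ref{estimates} and \eqref{Phi},
$$2^{-n}\log M_n\leq\phi_n/n+c_{n-1}+\varepsilon_n.$$
Hence $\gamma$ is finite and $\liminf c_n\geq\gamma$. By \eqref{average}, also $\liminf\phi_n\geq\gamma$.

For the opposite inequality, we return to $A=K_X+B$ and improve \eqref{crude}. If there is no gap at $n$, then $\kappa_n\leq\kappa_{n-1}+\log2$, so
\begin{equation}\label{nogap}
\log(1/A^n)\leq n(2\Phi_n-\Phi_{n-1})+O(n^4).
\end{equation}
If there is a gap at $n$, we have a prime divisor $Z\leq\Delta\sim_{\Q}\lambda\xi$ with $\mu=1+\lambda\leq4Nb_n$. We claim that
\begin{equation}\label{anchor}
\mu^nA^n\geq v_{n-1}/M_n.
\end{equation}
When $Z$ is invariant, this follows from Lemma \ref{leaves}(1), because $\xi^n\cdot Z\leq\lambda A^n$.

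Otherwise $Z$ has some degree $e\geq1$ over $X$. Over the generic point of a prime divisor $Q\subset X$, the variety $P$ has only cyclic quotient singularities of order $m_Q$. So $Z$ restricts to effective $B$-integral divisors $\Gamma_\infty$ and $\Gamma_0$ on the two sections. They satisfy $\Gamma_\infty\sim_{\Q}eA+\Gamma_0$ and $\Gamma_\infty\leq\Delta|_{X_\infty}\sim_{\Q}\lambda A$. On a log resolution of $X$, let $\Psi$ have coefficient $1$ on the components of $\Gamma_\infty$ and on the exceptional divisors, and agree with $B$ elsewhere. Then $K+\Psi$ is big, and $\lfloor\Psi\rfloor$ supports a big divisor. The image of $\Psi$ on $X$ is at most $B+\Gamma_\infty$, so $\vol(K+\Psi)\leq\mu^nA^n$. Now \eqref{anchor} follows from Lemma \ref{boundary}.

Combining \eqref{crude}, \eqref{nogap}, and \eqref{anchor} gives
$$c_n\leq\max\left\{\phi_n-\frac{\phi_{n-1}}4,\ \ \frac{\phi_n}2+\frac{n-1}{2n}c_{n-1}+\frac{\gamma}{2n}\right\}+\varepsilon_n.$$
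Let $w_n=\max\{\phi_n-\gamma,\ c_{n-1}-\gamma,\ 0\}$. This is bounded, while $\phi_{n-1}$ is bounded away from zero. So for large $n$, either term gives $c_n-\gamma\leq(1-\frac1{2n})w_n+\varepsilon_n$. Using this at $n$ and $n+1$, together with \eqref{average}, we get
$$w_{n+2}\leq\left(1-\frac1{4n+4}\right)w_n+\varepsilon_n.$$
Since $\sum1/n$ diverges and the errors are summable, $w_n\to0$. Thus $\phi_n$ and $c_n$ both tend to $\gamma$. Finally, $\ell_n>\ell_{n-1}$ for large $n$, so $\ell_n=\log(1/v_n)$.
\end{proof}

\begin{proposition}\label{alpha}
Let $(X,B,S)$ be a basic triple of dimension $n$, type $(k,d)$, and ratio $\rho>4(n+1)$. There is an effective $\Q$-divisor $\Gamma$ such that $(X,B+\Gamma)$ is not klt and
$$\deg\Gamma\leq M_{n-1}^{o(1)}\max\{k,\ M_{n-1}^3/\rho\}.$$
\end{proposition}

\begin{proof}
Work on the torsion cover. Proposition \ref{estimates} and Theorem \ref{volume} give
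$$\Sigma_n\leq\Phi_{n-1}+\Phi_{n+1}-\Phi_n-\log\rho+O(n^3)=(3+o(1))\log M_{n-1}-\log\rho.$$
By \eqref{product} and Lemma \ref{nonklt}, there is a non-klt divisor on $(\widetilde{X},\widetilde{B})$ in a class $\lambda A$ such that $\tau\lambda$ satisfies the required bound. It remains to descend it to $X$ at the cost of a factor $O(n)$.

Write $-(K_X+B)\equiv qA$. If $q\leq(n+1)\lambda$, take $\Gamma=S$, which has degree at most $2\tau q$. Otherwise the stability threshold of the log Fano pair $(\widetilde{X},\widetilde{B})$ is at most $(n+1)\lambda/q<1$, because it is at most $n+1$ times the global lc threshold \cite[Theorem A]{BJ}. By Zhuang's theorem, a stability threshold less than $1$ is the infimum, over $G$-invariant divisors $E$ over $\widetilde{X}$, of the log discrepancy divided by the expected vanishing order \cite[Theorem 1.2]{Zhuang}. The maximal vanishing order is at least the expected one. So some $G$-invariant $E$ is a non-klt place of an effective divisor in the class $(n+2)\lambda A$. Averaging that divisor over $G$ does not change its order along $E$, and the average descends to $X$.
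\end{proof}

\section{Minimal Log Discrepancies of Calabi--Yau Pairs}\label{mainsection}

In this section we prove the main theorem.

\begin{theorem}\label{main}
For all sufficiently large $n$, the number $M_n$ is an integer, it is the ratio of a basic triple of dimension $n$, and $M_{n+1}=M_n(M_n+1)$. The smallest mld of a klt Calabi--Yau pair of dimension $n$ with standard coefficients is then $1/M_n$.
\end{theorem}

The remaining geometric input is the following descent, which can be viewed as a converse to Lemma \ref{greedy}.

\begin{proposition}\label{descent}
Let $(X,B,S)$ be a basic triple of dimension $n\geq3$ and type $(k,d)$. Suppose that $\Gamma\geq0$, that $(X,B+\Gamma)$ is not klt, and that
$$t=\frac{k+\deg\Gamma}{d}<\frac{\delta_{n-2}}2.$$
Then there is a basic triple of dimension $n-1$, type $(k',d')$, and ratio $\rho'$, such that
$$\rho'\geq1/t\qquad\text{and}\qquad d\leq(k+d')\rho'.$$
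\end{proposition}

\begin{proof}
For any prime divisor $Q$, the pair $(X,B+Q/m_Q)$ is not klt. Replacing $\Gamma$ and decreasing $t$ if necessary, we may therefore assume that
\begin{equation}\label{minimal}
\deg\Gamma\leq\deg(Q/m_Q)\quad\text{for all }Q.
\end{equation}

\textbf{Step 1}: We construct a new model. For $0\leq s\leq1$, put $\epsilon=(k+s\deg\Gamma)/d\leq t$. The pair $(X,B+(1-\epsilon)S+s\Gamma)$ is Calabi--Yau. It is klt for $s=0$ and not for $s=1$. Fix the first $s$ for which it is not klt. The pair is then lc, and we choose a divisor $E$ with log discrepancy zero. We have $E\neq S$, since $S$ has coefficient less than $\epsilon$ in $s\Gamma$.

Let $X_1\to X$ extract $E$ if it is exceptional, and let $X_1=X$ otherwise. On $X_1$ and on later models, write $B,S,\Gamma$ for the strict transforms with $E$ removed. Then
$$L=K+B+S+E\equiv\epsilon S-s\Gamma.$$
Since $(X,B+S)$ is lc, $L$ is at least the pullback of the ample divisor $K_X+B+S$. So $L$ and $S$ are big.

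A slightly smaller $s$ gives a klt Calabi--Yau pair on $X_1$ with $E$ in its boundary. We can thus run a $(-E)$-MMP, ending in a Mori fiber space $X_2\to W$. It contracts neither $E$ nor the big divisor $S$. Each flipped locus, and the image of each contracted divisor, lies in $E$. Hence $X_2\setminus E$ is an open subset of $X$. The pair $(X_2,B+(1-\epsilon)S+E)$ is lc, and over $W$ we have $L\equiv\epsilon_1S$ with $0<\epsilon_1\leq\epsilon$.

Suppose that the general fiber $F$ has dimension less than $n$. By Lemma \ref{raise} (or trivially, for a curve), $(F,B+(1-\epsilon_1)S+E)$ is lc. It is then a $t$-pair which is not klt. This contradicts Lemma \ref{reduce} if $\dim F\geq2$, and it contradicts $t<\delta_1$ if $\dim F=1$. So $W$ is a point and $X_2$ has Picard number $1$.

Apply Lemma \ref{raise} to the different of $B+(1-\epsilon)S$ on $E^\nu$, with $D=\epsilon S|_{E^\nu}$. Inversion of adjunction then shows that $(X_2,B+S+E)$ is lc near $E$. It is lc away from $E$ because $X_2\setminus E\subset X$.

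\textbf{Step 2}: We restrict to a boundary divisor. Let $\Lambda=\Cl(X_2,B)$, and normalize degrees on $X_2$ by orders of quotients of $\Lambda$, as before. Exactly one prime divisor $Q$ of $X$ is missing from $X_2\setminus E$. It is $E$ if $X_1=X$, and it is the contracted divisor otherwise. Thus $\Lambda/\Z E=\Cl(X\setminus Q,B)$, and \eqref{minimal} gives
$$\deg_{X_2}E=\deg(Q/m_Q)\geq\deg\Gamma.$$

Label $\{S,E\}=\{S_1,S_2\}$ so that $S_1$ has the larger degree. Then $L\equiv\epsilon'S_1$ with $0<\epsilon'\leq\epsilon_1\leq t$. Adjunction for $(X_2,B+(1-\epsilon')S_1+S_2)$ gives a $t$-pair on $S_2^\nu$. By Lemma \ref{reduce} it is klt, so the pair on $X_2$ is plt near $S_2$, and $S_2$ is normal.

Choose a component $S'$ of $S_1|_{S_2}$, and let $1/r$ be its coefficient. Lemma \ref{reduce} gives a birational contraction $S_2\dashrightarrow X'$ and a basic triple $(X',B',S')$ of ratio $\rho'=r/\epsilon'\geq1/t$. All other components of $S_1|_{S_2}$ are contracted.

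\textbf{Step 3}: We show that $d'\geq\deg_{X_2}S_1$. Restriction to $S_2$, followed by pushforward, defines a homomorphism
$$\Lambda\longrightarrow\Cl(X'\setminus S',B'),$$
whose target has order $d'$. It suffices to show that the kernel is $\Z S_1$.

Let $D$ be in the kernel, chosen not to contain $S_2$. Its image on $X'$ has coefficient in $\frac1r\Z$ along $S'$. After subtracting a multiple of $S_1$, we may assume that this image is principal on $X'$. Then $D$ is neither ample nor anti-ample, so it has finite order $q$ in $\Lambda$. Write $qD=\dv g$. The restriction of $g$ to $S_2$ is a $q$th power. So $S_2$ splits into $q$ components in the irreducible cyclic cover of $X_2$ defined by $g^{1/q}$. Since $D$ is $B$-integral, our pair pulls back to a pair with effective boundary, which is plt near these components. They are therefore disjoint. Their union is ample, hence connected, so $q=1$.

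We conclude that $d'\geq\deg\Gamma$, and so $d=(k+\deg\Gamma)/t\leq(k+d')\rho'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call a basic triple of dimension $n$, or its type, \textit{admissible} if
$$\rho\geq M_n^{3/4}\qquad\text{and}\qquad k\rho^2\geq M_n^2/4.$$
Admissible triples exist in every dimension by Lemma \ref{greedy}.

Take one with $n$ large, and put $u=M_{n-1}$. Then $\rho\geq u^{3/2}$ and $k\rho^2\geq u^4/4$. For the divisor $\Gamma$ of Proposition \ref{alpha},
\begin{equation}\label{tbound}
t=\frac{k+\deg\Gamma}{k\rho}\leq u^{o(1)}\max\left\{\frac1\rho,\ \frac{u^3}{k\rho^2}\right\}\leq u^{-3/4}.
\end{equation}
As $M_{n-2}\leq u^{1/2}$, Proposition \ref{descent} applies. The new triple satisfies $u^{3/4}\leq1/t\leq\rho'\leq u$ and
\begin{equation}\label{parent}
k(\rho-\rho')\leq k'\rho'^2.
\end{equation}
So $k'\rho'^2\geq k\rho/2\geq u^2/4$, and the new triple is admissible too. Also, $t\geq1/u$ and \eqref{tbound} force $k\rho^2\leq u^5$. Thus each large dimension has only finitely many admissible types. By K\"onig's lemma, there is an infinite sequence of admissible types $(k_n,k_n\rho_n)$, one in each large dimension, with consecutive terms related by \eqref{parent}.

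We claim that $k_n$ is eventually constant. Put $\psi_n=\log(k_n\rho_n^2)-\gamma2^{n+1}$. We have $\psi_n\leq\log k_n$ because $\rho_n\leq M_n\leq\exp(\gamma2^n)$, and $\psi_n\geq-o(2^n)$ by admissibility. Since $\rho_n/\rho_{n+1}\leq M_n^{-1/2}$, squaring \eqref{parent} gives
$$\psi_{n+1}+\log k_{n+1}\leq2\psi_n+\eta_n,\qquad\eta_n=-2\log(1-M_n^{-1/2}).$$
The $\eta_n$ are decreasing and summable. Iterating, we obtain
$$\log k_n\geq\psi_n\geq\sigma_n-\eta_n,\qquad\text{where }\ \sigma_n=\sum_{i\geq1}2^{-i}\log k_{n+i}\geq0.$$
Therefore $\sigma_{n-1}=\frac12(\log k_n+\sigma_n)\geq\sigma_n-\frac12\eta_n$, and so $\sigma_n$ converges. Then $\log k_n=2\sigma_{n-1}-\sigma_n$ converges as well. The $k_n$ are integers, so they are eventually equal to a constant $k$.

From that point on, \eqref{parent} reads $\rho_{n+1}\leq\rho_n(\rho_n+1)$. The numbers $r_n=\rho_n/M_n$ lie in $[1/(2\sqrt{k}),1]$, and Lemma \ref{greedy} gives
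$$r_{n+1}\leq r_n\,\frac{\rho_n+1}{M_n+1}\leq r_n.$$
Their limit $r>0$ satisfies $r\leq r^2$, so $r=1$. Hence $\rho_n=M_n$ for all large $n$, and $M_{n+1}=M_n(M_n+1)$. The equality case of Lemma \ref{greedy} shows that $M_n$ is an integer.

Finally, a basic triple of ratio $M_n$ gives the klt Calabi--Yau pair $(X,B+(1-\frac1{M_n})S)$, which has standard coefficients. It attains the bound \eqref{mldbound}.
\end{proof}

\section{Applications}\label{applications}

We now remove the boundary from an extremal pair, losing only a bounded factor in the mld. As in \cite{Esser}, we take the quotient of a hypersurface by a group of diagonal symmetries which acts freely in codimension $1$, and we read off a log discrepancy from the mirror charges. The use of one monomial containing many variables is borrowed from Totaro \cite{Totaro}.

\begin{theorem}\label{varieties}
There is a constant $C$ such that, for every large $n$, some klt Calabi--Yau variety of dimension $n$ has mld between $1/M_n$ and $C/M_n$.
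\end{theorem}

\begin{proof}
Fix $n_0$ such that Theorem \ref{main} holds for $n\geq n_0$, and put $l=M_{n_0}$. Take the torsion cover of a basic triple of dimension $n_0$ and ratio $l$. Form the affine cone $Y$ of Section \ref{setup} for $A=K+B+S$, so that $k=1$ and $d=l$. Then $Y$ is klt, and $\omega_Y=f\omega$ is a generator of $K_Y$ of weight $l-1$. The lc threshold of $f$ is $1-\frac1l$ at the vertex and at least $1$ elsewhere.

Let $n=n_0+r+1$ with $r\geq1$. Set $u=M_{n-1}$, and $e_i=M_{n_0+i-1}+1$ for $1\leq i\leq r$. The recursion gives $u=le_1\cdots e_r$ and $\sum1/e_i=1/l-1/u$. Define integers
$$b=u+l,\qquad c=1+\frac{u^2(l-1)}{l^2},\qquad m=1+\frac{ub(l-1)}{l^2},$$
and the polynomial
$$g=x_1^{e_1}+\cdots+x_r^{e_r}+z^bw^l+x_1\cdots x_rzw^c.$$
Its \textit{mirror charges} are the exponents that express $x_1\cdots x_rzw$ as a product of rational powers of the monomials of $g$. They are
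$$q_i=\frac{m-1}{me_i}\quad(1\leq i\leq r),\qquad\frac{m-1}{mb},\qquad\frac1m,$$
and their sum is $1/l$.

Let $\mathbb{G}$ be the one-dimensional group of diagonal matrices that scale all monomials of $g$ by a common character $\chi$. The character $\psi$ of the monomial $z^{b/l}w$ satisfies $\psi^l=\chi$. Let $\mathbb{G}$ act on $Y$ through $\psi$. It preserves
$$H=\{f+g=0\}\subset Y\times\mathbb{A}^{r+2}.$$
Solving for the weights of $g$ shows that the identity component acts with positive weights. So $X'=(H\setminus\{0\})/\mathbb{G}$ is projective of dimension $n$.

First, $H$ is klt away from the origin. Let $\mathfrak{a}$ be the ideal generated by the monomials of $g$. After rescaling coordinates, $f+g$ is a general combination of generators of $(f)+\mathfrak{a}$. By adjunction, it suffices to see that this ideal has lc threshold greater than $1$ at each of its zeros $(y,p)\neq0$. That threshold is at least $\lct_y(f)+\lct_p(\mathfrak{a})$, which settles the case $y\neq0$. If $p\neq0$, then exactly one of $z,w$ is nonzero at $p$. For $w\neq0$ we have $\lct_p(\mathfrak{a})\geq1$, and for $z\neq0$ we have $\lct_p(\mathfrak{a})\geq\frac1l+\frac1{e_1}$. Both exceed $\frac1l$, as required. Being normal and connected, $H\setminus\{0\}$ is irreducible.

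Next, $\mathbb{G}$ acts freely in codimension $1$. At the generic point of a divisor of $H$, at most one of $x_1,\ldots,x_r,z,w$ vanishes. An element of the stabilizer fixes the other coordinates, so it has $\chi=1$. If the vanishing coordinate is $z$ or some $x_i$, the last monomial of $g$ shows that the element is trivial. If it is $w$, the divisor dominates $Y$. Then $\psi=1$, and again the element is trivial.

Hence $X'$ is a klt variety, with no boundary. The residue of
$$\frac{\omega_Y\wedge dx_1\wedge\cdots\wedge dx_r\wedge dz\wedge dw}{f+g}$$
generates $K_H$. Its character has finite order, because the mirror charges add up to $1/l$. So $K_{X'}\sim_{\Q}0$.

To bound the mld, use the coordinates $y_i=x_i^{e_i}$, $y_0=x_1\cdots x_rzw^c$, and $z^{b/l}w$ on the quotient of the torus by $\ker\psi$. Setting the last coordinate equal to $1$ identifies $X'$ birationally with
$$\{f+1+y_0+\cdots+y_r=0\}\subset Y\times\mathbb{A}^{r+1}.$$
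The trivializing pluricanonical form of $X'$ becomes a power of the residue of
$$\frac{y_0^{1/m}y_1^{q_1}\cdots y_r^{q_r}\ \omega_Y\wedge d\log y_0\wedge\cdots\wedge d\log y_r}{f+1+y_0+\cdots+y_r}.$$
So the divisor $\{y_0=0\}$ has log discrepancy $1/m$. Since $M_n=u(u+1)\leq2lm$, we may take $C=2l$. The lower bound is \eqref{mldbound}.
\end{proof}

Together, our results show that the three extremal problems of the introduction depend on one constant.

\begin{corollary}\label{equivalent}
The following statements are equivalent.
\begin{enumerate}
\item In every dimension $n$, the smallest mld of a klt Calabi--Yau pair with standard coefficients is $1/(s_{n+1}-1)$.
\item The varieties of \cite{Esser} have the smallest mld among klt Calabi--Yau varieties, up to a factor independent of the dimension.
\item Koll\'ar's pairs are optimal on a logarithmic scale, that is, $\log(1/v_n)\sim n\log s_{n+2}$.
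\item $\gamma=\gamma_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $u_n=s_{n+1}-1$. Esser's varieties have mld within a bounded factor of $1/u_n$ \cite[Lemma 8.1]{ET}. So each of (1), (2), and (3) implies (4), by Theorems \ref{main}, \ref{varieties}, and \ref{volume}, respectively.

Conversely, Lemma \ref{greedy} shows that $R_n=M_n/u_n$ satisfies $R_1=1$ and
$$R_{n+1}\geq R_n\,\frac{M_n+1}{u_n+1}\geq\frac{R_n(R_n+1)}2.$$
If some $R_n$ exceeds $1$, then $\log R_n$ grows at least like a positive multiple of $2^n$, and $\gamma>\gamma_0$. Thus (4) implies $M_n=u_n$ for all $n$. Now (1) and (2) follow from \eqref{mldbound} and the examples of Liu and Esser, and (3) follows from Theorem \ref{volume}.
\end{proof}

\end{document}
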